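\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gbb}{\mathbb{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\YM}{\mathrm{YM}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Small area expansion of the Yang--Mills measure\\ on surfaces of positive genus:\\ Makeenko--Migdal equations and Feynman series}
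\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare two definitions of Wilson loop expectations for $\SU(N)$ Yang--Mills theory on a closed oriented surface of positive genus. One is given by the Yang--Mills measure. The other is the Feynman series in holomorphic gauge, expanded around flat connections and integrated over their moduli space. When the degree of the bundle is coprime to $N$, we prove that the Feynman series of any product of Wilson loops converges, and that it gives the exact expectation up to $O(e^{-c/T})$ as the area $T$ goes to $0$. For the other bundles the moduli space is singular. The two definitions then agree to all orders away from reducible connections, and they agree on Wilson loops to any prescribed order once the genus is large. This answers a question of Nguyen in positive genus, and extends to Wilson loops Witten's perturbative description of the partition function. The proof adapts the method used by Dahlqvist and Lemoine for the large $N$ limit: both expansions solve the Makeenko--Migdal equations, and we show that these have a single solution up to normalisation.
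\end{abstract}

\section{Introduction}

Quantum Yang--Mills theory is usually computed by Feynman diagrams, on the understanding that they give the asymptotic expansion of the theory at weak coupling. In two dimensions this can be put to the test, because the theory also exists as a probability measure \cite{Dri,Sen97,Lev03}. That measure is built from the heat kernel of the structure group, and its construction makes no reference to diagrams.

We consider a closed connected oriented surface $\Sigma$ of genus $g\ge1$ and the group $G=\SU(N)$, with $N$ fixed. The coupling constant is absorbed in the total area $T$. We ask whether the Feynman series of a Wilson loop describes its expectation as $T\to0$.

Let us review earlier work. On the plane, Staudacher and Krauth \cite{SK} summed the series in holomorphic gauge for a circle and found that it differs from the exact answer. Bassetto and Griguolo \cite{BG} traced the difference to instantons on the sphere; see also \cite{GP}, and \cite{Gri} for the torus. Nguyen \cite{Ng1} posed the comparison of the two definitions as a mathematical question. He settled it for simple loops on the sphere and conjectured the answer for other loops there. In \cite{Ng1,Ng2} positive genus is left aside, because the moduli of flat connections produce zero modes. In that case the partition function is described to all orders by Witten's formula \cite{Wit92,Liu,JK}. For Wilson loops, the leading term is the Atiyah--Bott--Goldman expectation \cite{For,Sen03}; see \cite{DaNo} for recent work on this limit. A different scheme, which recovers the exact theory by cutting the surface into pieces treated in axial gauge, is developed in \cite{IM}. We know of no earlier result identifying the higher order terms of general Wilson loops with diagrams on the moduli space.

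In this article we obtain this identification for loops with arbitrary self-intersections and homotopy classes. Our tool is the family of equations of Makeenko and Migdal \cite{MM,Lev17,DGHK}. Uniqueness of their solutions has been used to prove convergence as $N\to\infty$, on the sphere in \cite{DN,Hal} and in positive genus in \cite{DL,Dah}. We take from \cite{DL} the idea that these equations make the difference of two solutions a homotopy invariant.

The rest of the introduction states the results, compares them with the known semiclassical results, and outlines the proof. Section 2 collects facts on punctured surfaces and flat connections. Section 3 defines the two expansions and reduces their comparison to an existence and a uniqueness statement. These are proved in Sections 5 and 4 respectively. Section 6 estimates the remainders. An appendix relates our form of the Makeenko--Migdal equations to the usual one.

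\subsection{Yang--Mills measure and Feynman series, statement of results}

We begin with a heuristic description; the definitions are in Section 3. Fix a smooth area measure $\mu$ of mass $1$, a complex structure on $\Sigma$, and a bundle of degree $d$. The last choice amounts to the central element $z=e^{2\pi id/N}I_N$, and $d=0$ is the trivial bundle. The Yang--Mills measure with area $T\mu$ formally has density $\exp(-\frac1{2T}\int|F_A/d\mu|^2d\mu)$. We write $\E_T$ for its expectation.

Let $M$ be the moduli space of irreducible flat connections, $2n$ its dimension and $\omega$ its symplectic form. In holomorphic gauge one writes a complexified connection as $A=\alpha+\varphi$, where $[\alpha]\in M$ and $\varphi$ has type $(1,0)$ and no harmonic part. The curvature $\xi=d_\alpha\varphi$ is then linear in $\varphi$. Hence $\varphi=K_\alpha\xi$ for a Green operator $K_\alpha$, and the action makes $\xi$ a white noise of intensity $T\mu$. The Faddeev--Popov determinant cancels the Jacobian of $K_\alpha$. What remains from the zero modes is the volume form of the Atiyah--Bott form on the slice where $\xi$ is fixed. This form is
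\[
\sigma_\xi=\omega-\int_\Sigma\la\xi,\Omega\ra,
\]
where $\Omega$ is the curvature of the universal bundle along $M$. The Feynman series of an observable $W$ is therefore the Wick expansion
\[
\sF(W;T)=\sum_{k\ge0}\sF_k(W)T^k=\int_M\E_\xi\Big[W(\alpha+K_\alpha\xi)\,\frac{\sigma_\xi^n}{n!}\Big].
\]

An observable will be a smooth, conjugation invariant function of the holonomies along finitely many loops of an embedded graph. It is \emph{polynomial} if it is a polynomial in their matrix entries. Products of Wilson loops in arbitrary representations are polynomial.

\begin{thm}\label{thm:coprime}
Let $g\ge1$ and $\gcd(N,d)=1$. For every polynomial observable $W$, the series $\sF(W;T)$ converges for all $T\in\C$, and there are $c,C>0$ such that for $T>0$ small enough
\[
\Big|\E_T[W]-\frac{\sF(W;T)}{\sF(1;T)}\Big|\le Ce^{-c/T}.
\]
\end{thm}

In particular the normalised Feynman series does not depend on the complex structure, and the asymptotic series of $\E_T[W]$ is convergent.

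When $N$ and $d$ are not coprime, there are reducible flat connections and $M$ is not compact. One cannot then expect a power series to all orders. For $N=2$ and $d=0$, the partition function already has a term in $T^{g-3/2}$ \cite{Wit92}. We prove the following two substitutes.

\begin{thm}\label{thm:finite}
For every $N\ge2$ and $m\ge1$ there is $g_0$ such that the following holds for $g\ge g_0$ and all $d$. For every observable $W$, the integrals defining $\sF_0(W),\dots,\sF_{m-1}(W)$ converge absolutely, and
\[
\E_T[W]=\frac{\sum_{k<m}\sF_k(W)T^k}{\sum_{k<m}\sF_k(1)T^k}+O(T^m).
\]
\end{thm}

Call an observable \emph{regular} if it vanishes near the holonomies of reducible flat connections.

\begin{thm}\label{thm:formal}
Let $g\ge2$, or let $g=1$ and $\gcd(N,d)=1$. For every regular observable $W$, the unnormalised Yang--Mills integral of $W$ has an asymptotic expansion $\sE(W;T)$ in powers of $T$. There is a formal series $c(T)$, independent of $W$ and with $c(0)>0$, such that
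\[
\sF(W;T)=c(T)\,\sE(W;T).
\]
\end{thm}

\subsection{Atiyah--Bott--Goldman measure and Witten's formula}

Two special cases were known. The constant term $\sF_0(W)=\int_MW\omega^n/n!$ is the integral of $W$ against the Atiyah--Bott--Goldman measure \cite{AB,Gol}, so at order $0$ we recover the limit of \cite{For,Sen03}. For $W=1$ the Gaussian integral is explicit:
\[
\sF(1;T)=\int_M\exp\Big(\omega+\frac T2\int_\Sigma\la\Omega\wedge\Omega\ra\,d\mu\Big).
\]
In the coprime case this is Witten's polynomial \cite{Wit92}. The weight $\sigma_\xi^n$ is the one that appears in his argument. Our results differ from these in the following ways.
\begin{itemize}
\item Witten's localisation concerns equivariantly closed insertions and produces intersection numbers. Wilson loops are not of this kind, and their coefficients involve iterated integrals of Green functions along the loops.
\item We obtain all the corrections to the Atiyah--Bott--Goldman limit, with an exponentially small remainder in the coprime case.
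\item We use no intersection theory, and we do not compute $c(T)$, which cancels from expectations.
\end{itemize}
We work in holomorphic gauge only, and make no claim about Coulomb gauge.

\subsection{Strategy of proof via Makeenko--Migdal deformations}

The argument of \cite{DL} runs as follows. Along certain variations of the face areas, the derivative of a Wilson loop is expressed through simpler loops. By induction, the difference of two solutions is constant along these variations. One can then empty the faces that a homotopy has to cross. For a loop with non-zero homology every variation of total mass zero is allowed, while in general the winding function imposes a constraint. The conclusion depends on boundary conditions, that is, on knowing the result for a special class of loops.

We follow this scheme with three changes. First, an area derivative lowers the order of a series by one, so we induct on the order instead of the complexity of the loop. Second, the constraint now lies in the homology $H_0$ with coefficients in the adjoint bundle. This group vanishes at an irreducible connection, so all variations are allowed. The lowest order term of the difference of two solutions therefore sees only homotopy classes, and defines a linear form on functions on $M$. Third, the equations at the next order force this form to vanish on divergences. It is thus a multiple of the volume, and no boundary condition is needed.

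It remains to see that the Feynman series is a solution. We replace $\mu$ by finitely many atoms, which turns $A$ into a meromorphic connection with Gaussian residues. Moving an atom is then an isomonodromic deformation. Such deformations are known to be symplectic \cite{Hit,Boa,Kri}, and we prove the version that we need. The use of braid moves to study holonomy fields goes back to \cite{Gab}.

\section{Homotopy and flat connections on punctured surfaces}

The Lie algebra $\g$ of $G$ carries the inner product $\la X,X'\ra=-N\Tr(XX')$, which we extend bilinearly to $\g_\C$. We write $(e_i)$ for an orthonormal basis. The assumptions of Theorem \ref{thm:formal} are in force throughout.

\subsection{Spaces of holonomies}

Fix two points $o,x_0\in\Sigma$ and set $\Sigma'=\Sigma\setminus\{x_0\}$. For a puncture $p$, let $\ell_p$ be a lasso based at $o$ going once positively around $p$. For a finite set $S\subset\Sigma'\setminus\{o\}$, let $R_S$ be the set of morphisms $h:\pi_1(\Sigma'\setminus S,o)\to G$ with $h(\ell_{x_0})=z$. In standard generators it is defined by the relation
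\begin{equation}\label{eq:rel}
[U_1,V_1]\cdots[U_g,V_g]=z\prod_{p\in S}h(\ell_p).
\end{equation}
If $S\ne\emptyset$, then $R_S\simeq G^{2g+|S|-1}$, and its Haar measure $dh$ does not depend on the choice of free generators. For $S'\subset S$ we identify $R_{S'}$ with the subset of $R_S$ where $h(\ell_p)=1$ for all $p\notin S'$.

Let $R^\circ\subset R_\emptyset$ be the set of irreducible morphisms, those for which $\Ad\,h$ fixes no non-zero vector. At such points the product of commutators is a submersion \cite{Gol}. Hence $h\mapsto(h(\ell_p))_{p\in S}$ is a submersion near $R^\circ$. The quotient $M=R^\circ/G$ is a non-empty connected manifold of dimension $2n=(2g-2)\dim G$, the moduli space of stable bundles with fixed determinant \cite{NS,AB}. If $\gcd(N,d)=1$, then $R^\circ=R_\emptyset$ and $M$ is compact.

For $S\neq\emptyset$, let $\cO_S$ be the space of smooth invariant complex functions on $R_S$ that vanish near $R_\emptyset\setminus R^\circ$. A \emph{covariant} is a smooth equivariant map $R_S\to\g_\C$ with the same vanishing property. We extend functions and covariants from invariant submanifolds by tubular neighbourhoods and averaging, without further comment.

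Let $\kappa(U)$ be the traceless part of $(U-U^*)/2$. This map is equivariant and $\kappa(e^X)=X+O(|X|^2)$. For a further puncture $y\notin S$, set $Y=\kappa(h(\ell_y))$ on $R_{S\cup y}$. Near $R_S$, it is a defining function of this submanifold. If $W\in\cO_{S\cup y}$ vanishes on $R_S$, then
\[
W=\la\nabla_yW,Y\ra+O(|Y|^2)
\]
for a unique covariant $\nabla_yW$ on $R_S$. If moreover $\nabla_yW=0$, we say that $W$ \emph{vanishes to second order}. In that case $W=\sum Q_{ij}Y_iY_j$ near $R_S$ with $Q$ smooth, and we set
\[
\Delta_y^\perp W=2\sum_iQ_{ii}\big|_{R_S}\in\cO_S.
\]

\subsection{Fusion and point pushing}\label{sec:push}

\emph{Fusion:} Let $D\subset\Sigma'\setminus\{o\}$ be a disc containing $y$ and exactly one point $p$ of $S$. Restricting $h$ to loops that avoid $D$ defines a map $\pi_D:R_{S\cup y}\to R_S$. It is the identity on $R_S$.

\smallskip
\emph{Point pushing:} Choose simple loops $\gamma_1,\dots,\gamma_{2g}$ based at $y$ that cut $\Sigma$ into a polygon containing $o$, $x_0$ and $S$ in its interior. Let $\beta_k$ be a loop based at $o$ that crosses $\gamma_k$ once and meets no other $\gamma_l$. Take the lassos $\ell_p$, $p\in S$, inside the polygon. Then the $h(\beta_k)$ and the $h(\ell_p)$ are coordinates on $R_{S\cup y}$.

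Pushing $y$ once around $\gamma_k$ is a diffeomorphism supported in a thin annulus, the product of two opposite Dehn twists \cite[\S4.2]{FM}. Let $\tau_k$ be the induced transformation of $R_{S\cup y}$. It changes only the coordinate $h(\beta_k)$, which it multiplies on the left by $h(b_k)h(\ell_y)^{\pm1}h(b_k)^{-1}$ for some loop $b_k$. It conjugates $h(\ell_y)$ by $h(c_k)$, where $c_k$ is homotopic in $\Sigma$ to $\gamma_k^{\pm1}$ joined to $o$ along the tail of $\ell_y$. The $c_k$ generate $\pi_1(\Sigma,o)$. With $C_k=\Ad\,h(c_k)$, we get
\begin{equation}\label{eq:push}
Y\circ\tau_k=C_kY,\qquad f\circ\tau_k-f=df(v_k(Y))+O(|Y|^2)
\end{equation}
for every smooth function $f$. Here $v_k(X)$ is the tangent vector that moves $h(\beta_k)$ by $\pm\Ad\,h(b_k)X$ and fixes the other coordinates. For $\Phi=(\Phi_k)\in\g^{2g}$, set
\[
B\Phi=\sum_k(C_k^{-1}-1)\Phi_k,\qquad V_\Phi=\sum_kv_k(C_k^{-1}\Phi_k).
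\]

\begin{lem}\label{lem:push}
The map $B$ is onto at every point of an invariant neighbourhood of $R^\circ$ in $R_S$. At $h\in R^\circ$, the map $\Phi\mapsto V_\Phi$ is an isomorphism from $\ker B$ to $T_hR^\circ$.
\end{lem}
\begin{proof}
A vector orthogonal to the range of $B$ is fixed by every $C_k$. At a point of $R^\circ$ it must vanish, and surjectivity is an open condition. Next, $\Phi\mapsto V_\Phi$ is an isomorphism onto the tangent vectors that fix all $h(\ell_p)$, $p\in S$. Applying the second formula of \eqref{eq:push} to $f=Y$ gives $dY(v_k(X))=(C_k-1)X$ on $R_S$. Hence $dY(V_\Phi)=-B\Phi$. So $V_\Phi$ also fixes $h(\ell_y)$ exactly when $B\Phi=0$.
\end{proof}

\subsection{Flat connections and Green operators}

On the trivial bundle over $\Sigma'$, fix a connection $\alpha_0$ that is flat near $x_0$, with holonomy $z$ around $x_0$. Since $z$ is central, parallel transport extends the adjoint bundles of Lie algebras and of groups across $x_0$. By a connection we mean $\alpha_0$ plus a smooth adjoint-valued $1$-form on $\Sigma$. Gauge transformations are smooth sections over $\Sigma$ of the bundle of groups. Holonomies along loops of $\Sigma'$ are multiplied in the order of concatenation. They identify the gauge classes of irreducible flat connections with $M$.

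Fix a complex structure $J$, with Hodge operator $\star\,dw=-i\,dw$. Let $\alpha$ be flat and irreducible. The tangent space of $M$ at $[\alpha]$ is the space $H_\alpha$ of harmonic forms, $d_\alpha\eta=d_\alpha\!\star\eta=0$, and $\omega(\eta,\eta')=\int\la\eta\wedge\eta'\ra$. The operator $d_\alpha\!\star d_\alpha$ is invertible. For an adjoint-valued $2$-current $\xi$ and $\eta,\eta'\in H_\alpha$, set
\[
K_\alpha\xi=(\star-i)\,d_\alpha(d_\alpha\!\star d_\alpha)^{-1}\xi,\qquad
\Omega(\eta,\eta')=-2(d_\alpha\!\star d_\alpha)^{-1}[\eta\wedge\star\eta'],
\]
and $\sigma_\xi=\omega-\int\la\xi,\Omega\ra$. The form $\varphi=K_\alpha\xi$ has type $(1,0)$, solves $d_\alpha\varphi=\xi$, and satisfies $\int\la\varphi\wedge\eta\ra=0$ for all $\eta\in H_\alpha$. Since $[\varphi\wedge\varphi]=0$, the connection $A=\alpha+\varphi$ has curvature $\xi$. If $\xi=\sum X_p\delta_p$, then $\varphi$ is meromorphic with simple poles, of residues $X_p/2\pi i$.

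\begin{lem}\label{lem:sigma}
Fix $\xi=\sum X_p\delta_p$, and let $\delta_\eta A$ be the variation of $A=\alpha+K_\alpha\xi$ when $\alpha$ varies by $\eta\in H_\alpha$. Then $\int\la\delta_\eta A\wedge\delta_{\eta'}A\ra=\sigma_\xi(\eta,\eta')$.
\end{lem}
\begin{proof}
Take a family $\alpha(s,t)$ of flat connections. Write $\partial_s\alpha=\eta+d_\alpha\theta$ and $\partial_t\alpha=\eta'+d_\alpha\theta'$, where $\eta,\eta'$ are harmonic for $\alpha(s,t)$ and $\theta=\theta'=0$ at the origin. Equality of mixed derivatives at the origin gives $\partial_s\eta'-\partial_t\eta=d_\alpha u$, with $u=\partial_t\theta-\partial_s\theta'$. Differentiating $d_\alpha\!\star\eta=d_\alpha\!\star\eta'=0$ gives $d_\alpha\!\star d_\alpha u=-2[\eta\wedge\star\eta']$. Thus $u=\Omega(\eta,\eta')$.

We have $\partial_s\varphi\wedge\partial_t\varphi=0$ by type, and $\varphi$ is orthogonal to $\eta$ and $\eta'$ for all $(s,t)$. Therefore
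\[
\int\la(\eta+\partial_s\varphi)\wedge(\eta'+\partial_t\varphi)\ra-\omega(\eta,\eta')
=-\int\la\varphi\wedge(\partial_s\eta'-\partial_t\eta)\ra=-\int\la\xi,u\ra .\qedhere
\]
\end{proof}

Fix a metric compatible with $J$. Let $\lambda(\alpha)$ be the minimum of $1$ and the least eigenvalue of $d_\alpha^*d_\alpha$ on sections.

\begin{lem}\label{lem:green}
There is $C$, independent of $\alpha$, such that
\[
|K_\alpha(X\delta_p)(w)|\le\frac{C|X|}{\lambda(\alpha)\,\dist(w,p)},\qquad
\|\Omega(\eta,\eta')\|_\infty\le\frac{C\|\eta\|_2\|\eta'\|_2}{\lambda(\alpha)}.
\]
\end{lem}
\begin{proof}
On any disc, $\alpha$ is trivial in a unitary frame, so interior elliptic estimates are uniform in $\alpha$. Subtract from $(d_\alpha\!\star d_\alpha)^{-1}X\delta_p$ a cut-off logarithmic fundamental solution. The difference has a uniformly smooth Laplacian and $L^2$ norm $O(|X|/\lambda)$, hence $C^1$ norm $O(|X|/\lambda)$. The second bound follows in the same way, because harmonic forms of norm $1$ are uniformly smooth.
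\end{proof}

\section{Yang--Mills measure, Feynman series and Makeenko--Migdal equations}

\subsection{Heat kernel and Yang--Mills measure}

Let $\Delta_G$ be the Laplacian of $G$ and $\mathsf p_t$ the kernel of $e^{t\Delta_G/2}$. For $S\ne\emptyset$, $a\in(0,\infty)^S$ and a function $W$ on $R_S$, set
\begin{equation}\label{eq:YM}
\YM_a(W)=\int_{R_S}W(h)\prod_{p\in S}\mathsf p_{a_p}(h(\ell_p))\,dh.
\end{equation}

Let $\Gbb\subset\Sigma'$ be a graph with piecewise smooth regular edges, whose faces are discs and which has $o$ as a vertex. An \emph{observable} is $W=F(h(l_1),\dots,h(l_r))$, where $l_1,\dots,l_r$ are loops of $\Gbb$ based at $o$ and $F$ is a smooth function on $G^r$ invariant under simultaneous conjugation. It is \emph{regular} if $F$ vanishes near the image of $R_\emptyset\setminus R^\circ$. In that case $W\in\cO_S$ for every $S$ disjoint from the loops.

Let $S$ have one point $p$ in each face $f_p$, and let $a_p=T\mu(f_p)$. Then \eqref{eq:YM} is the Driver--Sengupta formula for the bundle of type $z$ \cite{Sen97,Lev03,Lev06}, and
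\[
\E_T[W]=\YM_a(W)/\YM_a(1).
\]

Let $\varrho_W$ be the image of the measure $W\,dh$ under $h\mapsto(h(\ell_p))_p\in G^S$. For $W\in\cO_S$, it has a smooth density near the identity, by the submersion property. Away from the identity the heat kernel is exponentially small. So, along any ray of $(0,\infty)^S$, the function $\YM_a(W)$ has the asymptotic expansion
\begin{equation}\label{eq:E}
\sE_S(W)=\Big(\exp\Big(\tfrac12\sum_pa_p\Delta_{G,p}\Big)\varrho_W\Big)(1)\in\C[[a_p:p\in S]].
\end{equation}
Substituting $a_p=T\mu(f_p)$ gives the series $\sE(W;T)$. The constant term $\varrho_W(1)$ is the integral of $W|_{R^\circ}$ against a smooth positive measure $\nu$ on $M$, which does not depend on $S$.

\subsection{Feynman series}

The holonomy of $\alpha+\varphi$ along a loop is a series of iterated integrals of $\varphi$, with constant term in $G$. Substituting these series in the Taylor series of $F$ gives a formal series $W(\alpha+\varphi)$, which makes sense for complex $\varphi$. This substitution respects products, the chain rule and word maps. For polynomial $F$ it is the convergent expansion of $W$. Put
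\[
\cW_\alpha(\xi)=W(\alpha+K_\alpha\xi)\,\frac{\sigma_\xi^n}{n!}.
\]
For $p$ outside the loops, let $\Delta_p$ be the sum over $i$ of the second derivatives in the directions $e_i\delta_p$.

\begin{dfn}
The Feynman coefficients of $W$ are
\begin{equation}\label{eq:F}
\sF_k(W)=\frac1{2^kk!}\int_M\int_{\Sigma^k}\Delta_{p_1}\cdots\Delta_{p_k}\cW_\alpha(0)\,d\mu(p_1)\cdots d\mu(p_k).
\end{equation}
\end{dfn}

This is Wick's rule for white noise. Two points $w,w'$ of the loops are joined by the propagator $\sum_i\int K_\alpha(e_i\delta_p)(w)\otimes K_\alpha(e_i\delta_p)(w')\,d\mu(p)$, as in \cite{Ng2}. The remaining lines have one or both ends on a factor $\Omega$.

\begin{lem}\label{lem:bound}
There is $\epsilon\in L^2(\mu)$, depending only on the loops, such that
\[
|\Delta_{p_1}\cdots\Delta_{p_k}\cW_\alpha(0)|\le C_k\|F\|_{C^{2k}}\,\lambda(\alpha)^{-2k}\prod_i\epsilon(p_i)^2\;\omega^n .
\]
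If $F$ is polynomial, $C_k\|F\|_{C^{2k}}$ can be replaced by $C^{k+1}$.
\end{lem}
\begin{proof}
Take $\epsilon(p)=1+\sum_j\int_{l_j}|dw|/\dist(w,p)$, which is $O(1+|\log\dist(p,\Gbb)|)$. In a fixed representation, the derivative of a holonomy in directions $\varphi_1,\dots,\varphi_j$ is a sum of $j!$ integrals over simplices, whose total domain is a cube. The parallel transports of $\alpha$ are unitary, so this derivative is bounded by $C^j\prod_i\|\varphi_i\|_{L^1}$, with norms taken along the loop. The ratio $\sigma_\xi^n/\omega^n$ is a polynomial of degree at most $n$ in $\xi$. Lemma \ref{lem:green} and the Leibniz and chain rules give the first claim. A polynomial $F$ is a matrix coefficient of a representation of $G^r$, which gives the second.
\end{proof}

For regular $W$ the integrand has compact support in $M$, so all the $\sF_k(W)$ are finite. In the coprime case $\lambda$ is bounded below. For polynomial $W$ we then have $|\sF_k(W)|\le C^{k+1}/k!$, so that $\sF(W;T)$ is entire.

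We shall also use \eqref{eq:F} with atomic measures. Let $W\in\cO_S$ and $\xi=\sum_{p\in S}X_p\delta_p$. The connection $\alpha+K_\alpha\xi$ is flat on $\Sigma'\setminus S$ and has holonomy $z$ around $x_0$. Its holonomies thus form a point of $R_S$ with coefficients in $\C[[X]]$, at which $W$ can be evaluated. Taking $\mu=\sum a_p\delta_p$ in \eqref{eq:F} and summing over $k$ defines
\[
\sF_S(W)=\int_M\Big(\exp\Big(\tfrac12\sum_pa_p\Delta_p\Big)\cW_\alpha\Big)(0)\in\C[[a_p:p\in S]].
\]

\subsection{Makeenko--Migdal equations, existence and uniqueness problem}

\begin{dfn}
A \emph{formal solution} of the Makeenko--Migdal equations is a family of linear maps $\sZ_S:\cO_S\to\C[[a_p:p\in S]]$, indexed by non-empty finite sets $S\subset\Sigma'\setminus\{o\}$, with the following properties for all $S$ and $y\notin S$.
\begin{enumerate}
\item[(S1)] $\sZ_S(W)=0$ if $W$ vanishes near $R_\emptyset$.
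\item[(S2)] $\sZ_{S\cup y}(W)|_{a_y=0}=\sZ_S(W|_{R_S})$.
\item[(S3)] If $D$ fuses $y$ with $p$, then $\sZ_{S\cup y}(W\circ\pi_D)$ is $\sZ_S(W)$ with $a_p$ replaced by $a_p+a_y$.
\item[(S4)] $\sZ_{S\cup y}(W\circ\tau_k)=\sZ_{S\cup y}(W)$ for the pushes of Section \ref{sec:push}.
\item[(MM)] If $W\in\cO_{S\cup y}$ vanishes to second order on $R_S$, then
\[
\partial_{a_y}\sZ_{S\cup y}(W)\big|_{a_y=0}=\tfrac12\,\sZ_S(\Delta_y^\perp W).
\]
\end{enumerate}
\end{dfn}

The appendix shows that (MM) contains the usual equation at a crossing. From now on $T$ also denotes the sum of the variables $a_p$. If $\sZ$ is a formal solution, so is $c(T)\sZ$ for any $c\in\C[[T]]$. Indeed the extra term in (MM) is $c'(T)\sZ_{S\cup y}(W)|_{a_y=0}$, which vanishes by (S2).

\begin{lem}\label{lem:exact}
The family $\sE$ is a formal solution.
\end{lem}
\begin{proof}
Property (S1) is clear from \eqref{eq:E}. Properties (S3) and (S4) hold for $\YM_a$, by the semigroup property of $\mathsf p_t$, its invariance under conjugation, and the invariance of $dh$. They pass to the expansions.

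Since $h(\ell_y)$ is one of the free coordinates of $R_{S\cup y}$, the density $\varrho_W$ restricted to $h(\ell_y)=1$ is $\varrho_{W|R_S}$. This gives (S2). If $W=\sum Q_{ij}Y_iY_j$, then $\varrho_W=\sum Y_iY_j\varrho_{Q_{ij}}$ near the identity. Its Laplacian in the variable $h(\ell_y)$, at $h(\ell_y)=1$, is $\varrho_{\Delta_y^\perp W}$. This gives (MM).
\end{proof}

The two main technical results are the following.

\begin{prop}[Existence]\label{prop:exist}
The family $\sF$ is a formal solution. For a regular observable $W$ on a graph with faces $(f_p)_{p\in S}$, the series $\sF(W;T)$ is $\sF_S(W)$ evaluated at $a_p=T\mu(f_p)$.
\end{prop}

\begin{thm}[Uniqueness]\label{thm:unique}
Every formal solution is of the form $c(T)\sE$ for some $c\in\C[[T]]$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
The two statements give $\sF=c(T)\sE$. In degree $0$ this reads
\begin{equation}\label{eq:nu}
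\omega^n/n!=c(0)\,\nu,
\end{equation}
so that $c(0)>0$.
\end{proof}

\section{Proof of uniqueness, stability under deformation of areas}

Let $\sZ$ be a formal solution whose homogeneous parts of degree less than $k$ vanish for all $S$. Write $\sZ^{k}$ for its part of degree $k$. We shall prove that
\begin{equation}\label{eq:goal}
\sZ_S^k(W)=c\,T^k\int_MW\,d\nu
\end{equation}
with $c$ independent of $S$ and $W$. Then $\sZ-cT^k\sE$ is a formal solution vanishing up to degree $k$, and Theorem \ref{thm:unique} follows by induction on $k$.

\subsection{All deformations are allowed}

For $W\in\cO_{S\cup y}$, put $\partial_y(W)=\partial_{a_y}\sZ^k_{S\cup y}(W)|_{a_y=0}$.

\begin{lem}\label{lem:allowed}
If $W$ vanishes on $R_S$, then $\partial_y(W)=0$.
\end{lem}
\begin{proof}
Suppose first that $W$ vanishes to second order. By (MM), $\partial_y(W)$ is the part of degree $k-1$ of $\frac12\sZ_S(\Delta_y^\perp W)$, which is zero. For general $W$ vanishing on $R_S$, it follows that $\partial_y(W)=L(\nabla_yW)$, where $L$ is a linear map on covariants. Every covariant $\Phi$ occurs, as the gradient of $W_\Phi=\la\Phi,Y\ra$ for an extension of $\Phi$.

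Each $\tau_j$ fixes $R_S$ pointwise, so \eqref{eq:push} gives $\nabla_y(W_\Phi\circ\tau_j)=C_j^{-1}\Phi$. By (S4), $L((C_j^{-1}-1)\Phi)=0$. Hence $L$ vanishes on every covariant of the form $B(\Phi_1,\dots,\Phi_{2g})$.

By (S1), we may cut off a given covariant $\Phi$ so that it is supported in the neighbourhood of Lemma \ref{lem:push}. There $\Phi=B\,B^*(BB^*)^{-1}\Phi$, and the components of $B^*(BB^*)^{-1}\Phi$ are covariants. So $L=0$.
\end{proof}

\subsection{Homotopy invariance}

\begin{lem}\label{lem:homotopy}
There is a linear form $\Lambda$ on $C_c^\infty(M)$ such that $\sZ_S^k(W)=T^k\Lambda(W|_{R^\circ})$ for all $S$ and $W\in\cO_S$.
\end{lem}
\begin{proof}
Let $p,q\in S$. Take $y\notin S$, and discs $D$ and $D'$ fusing $y$ with $p$ and with $q$ respectively. The function $W\circ\pi_D-W\circ\pi_{D'}$ vanishes on $R_S$. By (S3) and Lemma \ref{lem:allowed},
\[
(\partial_{a_p}-\partial_{a_q})\sZ^k_S(W)=\partial_y(W\circ\pi_D-W\circ\pi_{D'})=0.
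\]
So $\sZ_S^k(W)=T^k\Lambda_S(W)$ for a scalar $\Lambda_S(W)$. By (S2), $\Lambda_S(W)=\Lambda_{S'}(W|_{R_{S'}})$ whenever $\emptyset\ne S'\subset S$.

Suppose that $W\in\cO_{\{p\}}$ vanishes on $R_\emptyset$. By Hadamard's lemma, $W=\la\Phi,\kappa(h(\ell_p))\ra$ near $R_\emptyset$ for some covariant $\Phi$. For $q\neq p$, extend $\Phi$ to $R_{\{p,q\}}$. The same formula defines $\widetilde W\in\cO_{\{p,q\}}$, which vanishes on $R_{\{q\}}$. Using (S1), we get
\[
\Lambda_{\{p\}}(W)=\Lambda_{\{p,q\}}(\widetilde W)=\Lambda_{\{q\}}(0)=0.
\]
Hence $\Lambda_S(W)$ depends only on $W|_{R^\circ}$. Two sets of punctures are compared by passing to their union, so the resulting form does not depend on $S$.
\end{proof}

\subsection{Identification of the boundary value}

\begin{lem}
For every compactly supported vector field $V$ on $M$, $\Lambda(\operatorname{div}_\nu V)=0$.
\end{lem}
\begin{proof}
Lift $V$ to an invariant vector field on $R^\circ$. By Lemma \ref{lem:push}, the lift is $V_\Phi$ for an equivariant section $\Phi$ of $\ker B$ over $R^\circ$. Fix $S\neq\emptyset$. Near $R^\circ$ in $R_S$, the kernel of $B$ is a smooth vector bundle. We can therefore extend $\Phi$ to a family of covariants $(\Phi_j)$ with $B\Phi=0$ on all of $R_S$. Extend these further to $R_{S\cup y}$ and set
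\[
H_\Phi=\sum_j\big(W_{\Phi_j}\circ\tau_j-W_{\Phi_j}\big).
\]
This function vanishes on $R_S$, and $\nabla_yH_\Phi=B\Phi=0$. By (S4), $\sZ_{S\cup y}(H_\Phi)=0$. Then (MM) gives $\sZ_S(\Delta_y^\perp H_\Phi)=0$, and in degree $k$
\begin{equation}\label{eq:gauss}
\Lambda(\Delta_y^\perp H_\Phi)=0.
\end{equation}

It remains to identify $\Delta_y^\perp H_\Phi$ on $M$. Let $f$ be a smooth invariant function on $R_{S\cup y}$. Then
\[
H_{f\Phi}=fH_\Phi+\sum_j(f\circ\tau_j-f)\,W_{\Phi_j}\circ\tau_j.
\]
By \eqref{eq:push}, the last sum is $\sum_jdf(v_j(Y))\la C_j^{-1}\Phi_j,Y\ra+O(|Y|^3)$. On $M$ we therefore have
\[
\Delta_y^\perp H_{f\Phi}=f\,\Delta_y^\perp H_\Phi+2Vf.
\]
The argument leading to \eqref{eq:gauss} applies to the solution $\sE$ in degree $0$, with $f\Phi$ in place of $\Phi$. It gives $\int(f\Delta_y^\perp H_\Phi+2Vf)\,d\nu=0$ for all $f$. Thus $\Delta_y^\perp H_\Phi=2\operatorname{div}_\nu V$ on $M$, and \eqref{eq:gauss} is the claim.
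\end{proof}

Since $M$ is connected and oriented, every function in $C_c^\infty(M)$ with zero integral is the divergence of a compactly supported vector field. Hence $\Lambda$ is a multiple of $\nu$. This proves \eqref{eq:goal} and Theorem \ref{thm:unique}. \qed

\section{Proof of existence, stability under isomonodromy}

\subsection{Deforming the complex structure}

Fix $S\neq\emptyset$ and $W\in\cO_S$. Let $\cP$ be the manifold of irreducible flat connections, modulo the gauge transformations equal to $1$ on $S$. It is a principal bundle over $M$ with group $G^S/Z(G)$. Its tangent space is $H_\alpha\oplus\g^S$, where $(\eta,\zeta|_S)$ stands for the variation $\eta+d_\alpha\zeta$.

For $X\in\g^S$, put $\xi_X=\sum X_p\delta_p$ and $\vol_X=(\sigma_{\xi_X}^n/n!)\wedge d\zeta$. Here $d\zeta$ is the invariant volume form along the fibres. Define the formal series
\[
I^J(X)=\int_{\cP}W(\alpha+K_\alpha\xi_X)\,\vol_X .
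\]
Each $\Delta_p$ is $\Ad$-invariant. So, up to the volume of a fibre,
\begin{equation}\label{eq:FI}
\sF_S(W)=\big(e^{\frac12\sum a_p\Delta_p}I^J\big)(0).
\end{equation}

\begin{prop}\label{prop:iso}
Let $(J_t)_{t\in[0,1]}$ be a smooth family of complex structures that does not depend on $t$ near $S$. Then $I^{J_t}$ does not depend on $t$.
\end{prop}

\begin{proof}
\textbf{Step 1: a closed $2$-form.} Choose smooth local representatives $\alpha$ of the points of $\cP$. The connection $A=\alpha+K_\alpha^{J_t}\xi_X$ is then a smooth function on $[0,1]\times\cP\times\g^S$. Any derivative $b$ of $A$ is smooth outside $S$. Near $p\in S$, it is the sum of a smooth form and a smooth multiple of $dw/w$, where $w$ is a holomorphic coordinate centred at $p$. Since $dw\wedge dw=0$, the integral
\[
\hat\sigma(b,b')=\int_\Sigma\la b\wedge b'\ra
\]
converges absolutely. It defines a $2$-form on $[0,1]\times\cP\times\g^S$. This form is closed, being the pull-back of a form with constant coefficients.

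Differentiating $F_A=\xi_X$ gives $d_Ab=\sum\dot X_p\delta_p$, where $\dot X$ is the corresponding variation of $X$. So, for every smooth section $u$,
\begin{equation}\label{eq:moment}
\int_\Sigma\la d_Au\wedge b\ra=-\sum_p\la u(p),\dot X_p\ra .
\end{equation}
A change of representatives replaces $b$ by a conjugate of $b+d_Au$, with $u|_S=0$. By \eqref{eq:moment}, $\hat\sigma$ is globally defined.

\smallskip
\textbf{Step 2: its volume form.} Fix $t$ and let $\hat\sigma_t$ be the restriction of $\hat\sigma$ to $\cP\times\g^S$. The tangent space is spanned by three kinds of vectors:
\begin{enumerate}
\item[(i)] $\alpha$ varies by $\eta\in H_\alpha$ and $\dot X=0$, so that $b=\delta_\eta A$;
\item[(ii)] $\alpha$ varies by $d_\alpha\zeta$ and $\dot X_p=[X_p,\zeta(p)]$, so that $b=d_A\zeta$;
\item[(iii)] $\alpha$ is fixed, so that $b=K_\alpha\xi_{\dot X}$.
\end{enumerate}
On vectors (i), the form is $\sigma_{\xi_X}$, by Lemma \ref{lem:sigma}. Vectors (iii) are orthogonal to vectors (i) and (iii), by type and because $K_\alpha\xi$ has no harmonic part. By \eqref{eq:moment}, vectors (ii) are orthogonal to vectors (i), and they pair with vectors (iii) through $-\sum\la\zeta(p),\dot X_p\ra$. With $n'=n+|S|\dim G$ and a fixed sign, it follows that
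\begin{equation}\label{eq:top}
\hat\sigma_t^{\,n'}/n'!=\pm\,\vol_X\wedge dX .
\end{equation}

\smallskip
\textbf{Step 3: its kernel.} Let $b$ be a complex linear combination of derivatives of $A$ with $\dot X=0$. Thus $d_Ab=0$. The part $b^{0,1}$ is smooth, so there is a unique smooth section $u$ for which $b^{0,1}-\bar\partial_\alpha u$ is harmonic. Set
\[
\Theta(b)=\big(\Pi(b-d_Au),\,u|_S\big)\in(H_\alpha\oplus\g^S)\otimes\C,
\]
where $\Pi$ is the harmonic projection.

We claim that $\Theta(b)=0$ if and only if $b=d_Au$ with $u|_S=0$. Suppose that $\Theta(b)=0$. Then $b_0=b-d_Au$ has type $(1,0)$, and as currents
\[
d_\alpha b_0=d_Ab_0=-[F_A,u]=-\sum_p[X_p,u(p)]\,\delta_p=0.
\]
So $b_0$ is holomorphic on $\Sigma$, hence harmonic, and $\Pi b_0=0$ forces $b_0=0$. The converse is immediate.

For a complex tangent vector $v$ to $\cP$, let $\delta_vA$ be the derivative of $A$ at fixed $t$ and $X$. The linear map $v\mapsto\Theta(\delta_vA)$ is polynomial in $X$, and it is the identity at $X=0$. The equation $\Theta(\partial_tA+\delta_vA)=0$ therefore has a unique solution $v$ as a formal series in $X$. The claim holds for formal series as well, so
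\begin{equation}\label{eq:iso}
\partial_tA+\delta_vA=d_Au,\qquad u|_S=0.
\end{equation}
This condition does not depend on the representatives. The coefficients of $v$ are thus smooth, time-dependent, complex vector fields on $\cP$.

\smallskip
\textbf{Step 4: conclusion.} By \eqref{eq:iso} and \eqref{eq:moment}, the field $\partial_t+v$ lies in the kernel of $\hat\sigma$. Since $\hat\sigma$ is closed, Cartan's formula gives $(\partial_t+\mathcal L_v)\hat\sigma_t=0$. The field $v$ has no component along $\g^S$, so \eqref{eq:top} yields $(\partial_t+\mathcal L_v)\vol_X=0$ on $\cP$.

By \eqref{eq:iso} again, along $\partial_t+v$ the holonomies vary by a simultaneous infinitesimal conjugation. Hence $(\partial_t+v)W(A)=0$. The coefficients of $W(A)$ have compact support in $\cP$, and Stokes' formula gives
\[
\frac{d}{dt}I^{J_t}(X)=-\int_\cP\mathcal L_v\big(W(A)\vol_X\big)=0.\qedhere
\]
\end{proof}

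\subsection{Proof of Proposition \ref{prop:exist}}

Let $W$ be a regular function of the holonomies along finitely many loops, and let $\mathcal U$ be the complement of these loops in $\Sigma$. The function
\[
\mathcal K_k(p_1,\dots,p_k)=\int_M\Delta_{p_1}\cdots\Delta_{p_k}\cW_\alpha(0)
\]
is continuous on $\mathcal U^k$. We claim that it is locally constant.

Suppose first that the $p_i$ are distinct and different from $x_0$, and let $S$ be their set. Then $2^{-k}\mathcal K_k$ is the coefficient of $a_{p_1}\cdots a_{p_k}$ in $\sF_S(W)$. A small displacement of $p_1$ is realised by an isotopy $(\psi_t)$, supported in a small disc of $\mathcal U$, that is a translation in a holomorphic chart near $p_1$. Pulling back by $\psi_t$ acts trivially on $M$ and on the holonomies of the loops. So $\sF_{\psi_t(S)}(W)$ computed with $J$ equals $\sF_S(W)$ computed with $\psi_t^*J$. The latter structure agrees with $J$ near $S$. By Proposition \ref{prop:iso} and \eqref{eq:FI}, the value does not depend on $t$.

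In a product of components of $\mathcal U$, the tuples just considered form a connected dense subset. The claim follows by continuity.

Consequently \eqref{eq:F} depends on the measure, atomic or not, only through the masses of the components of $\mathcal U$. This proves the second assertion of the proposition. It also proves (S3), since $W\circ\pi_D$ is a function of loops avoiding $D$.

For (S4), move $y$ along $\gamma_k$ and let the loops follow the isotopy. We may alternate small moves of $y$, with the loops fixed, and small homotopies of the loops, with $y$ fixed. Moves of the first kind leave the series unchanged by the claim. So do those of the second kind, because the connection is flat off the punctures.

Property (S1) holds because the Taylor series of $W$ vanish. Property (S2) holds because, when $X_y=0$, the holonomy around $y$ is trivial.

It remains to prove (MM). Let $A$ be the connection with residues $(X_p)_{p\in S}$ only. It is flat and smooth near $y$. Let $P\in G_\C[[X]]$ be its parallel transport from $o$ to $y$ along the tail of $\ell_y$. Add the term $K_\alpha(X_y\delta_y)$ to $A$. Stokes' formula, applied to the first variation of the holonomy along $\ell_y$, gives
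\[
Y=\Ad_PX_y+O(|X_y|^2).
\]
If $W=\sum Q_{ij}Y_iY_j$, then $\cW_\alpha$ vanishes to second order in $X_y$, and only its quadratic term contributes to $\Delta_y\cW_\alpha$ at $X_y=0$. Since $\Ad_P$ preserves the bilinear form,
\[
\Delta_y\cW_\alpha\big|_{X_y=0}=2\sum_iQ_{ii}(A)\,\frac{\sigma_{\xi_X}^n}{n!}=(\Delta_y^\perp W)(A)\,\frac{\sigma_{\xi_X}^n}{n!}.
\]
Applying $\frac12\exp(\frac12\sum_{p\in S}a_p\Delta_p)$ at $X=0$ and integrating over $M$ gives (MM). \qed

\section{Proof of the remainder estimates}

Let $S$ have one point in each face, and set $\mathcal D=\frac12\sum_p\mu(f_p)\Delta_{G,p}$ on $G^S$. For $a_p=T\mu(f_p)$ we have $\YM_a(W)=(e^{T\mathcal D}\varrho_W)(1)$. The coefficients of $\sE(W;T)$ are $\sE_k(W)=\mathcal D^k\varrho_W(1)/k!$. Constants may change from line to line.

\subsection{Smooth moduli spaces}

\begin{proof}[Proof of Theorem \ref{thm:coprime}]
Convergence of the series was shown after Lemma \ref{lem:bound}. Over a neighbourhood of the identity, $R_S\to G^S$ is a proper real analytic submersion. So $\varrho_W$ is real analytic there.

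Take cut-off functions $0\le\chi_k\le1$ supported in this neighbourhood, equal to $1$ on a fixed smaller one, and with $|\partial^\beta\chi_k|\le(Ck)^{|\beta|}$ for $|\beta|\le2k$ \cite[Theorem 1.4.2]{Hor}. By analyticity, $\|\mathcal D^k(\chi_k\varrho_W)\|_\infty\le C(Ck)^{2k}$. Apply Taylor's formula to $e^{T\mathcal D}(\chi_k\varrho_W)$, and the Gaussian bound on the heat kernel to $(1-\chi_k)\varrho_W$. For all $k\ge1$ and small $T$, we get
\[
\Big|\YM_a(W)-\sum_{j<k}\sE_j(W)T^j\Big|\le C(CkT)^k+Ce^{-c/T}.
\]
The same holds for $W=1$. An estimate of this form is preserved, with other constants, under multiplication by a convergent power series. By Theorem \ref{thm:formal}, $\sE(W;T)\sF(1;T)=\sE(1;T)\sF(W;T)$ as formal series. Hence
\[
\big|\YM_a(W)\,\sF(1;T)-\YM_a(1)\,\sF(W;T)\big|\le C(CkT)^k+Ce^{-c/T}.
\]
The choice $k=\lfloor1/(eCT)\rfloor$ makes the right-hand side exponentially small. We conclude by dividing by $\YM_a(1)\sF(1;T)$, which has a positive limit.
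\end{proof}

\subsection{Reducible connections}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $g\ge3$. In the coordinates \eqref{eq:rel}, let $\Gamma:\g^{2g-4}\to\g$ be the right-trivialised differential of $[U_1,V_1]\cdots[U_{g-2},V_{g-2}]$. Set $s=\det(\Gamma\Gamma^*)$. This is a polynomial observable, since the $U_i$ and $V_i$ are holonomies of loops of the graph up to central factors, which $s$ ignores.

\smallskip
\textbf{Step 1: $\lambda(\alpha)\ge cs$ for flat $\alpha$.} Apply the Poincar\'e inequality to the lowest eigensection on a fixed cover by discs. If $\lambda(\alpha)$ is small, this gives a unit vector $X\in\g$ that is moved by at most $C\lambda(\alpha)^{1/2}$ by each $\Ad\,U_i$ and $\Ad\,V_i$. Each block of $\Gamma$ is a difference of two operators $\Ad\,h(l)$, for fixed words $l$ in these generators. So $|\Gamma^*X|^2\le C\lambda(\alpha)$, whence $s\le C\lambda(\alpha)$. In particular $s=0$ at reducible points.

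\smallskip
\textbf{Step 2: the set where $s$ is small.} The matrix $\Gamma\Gamma^*$ is a sum of $g-2$ non-negative matrices. The $i$-th one is conjugate to the analogous matrix for the single commutator $[U_i,V_i]$. Thus $s\ge s_1(U_i,V_i)$ for each $i\le g-2$, where $s_1$ is a non-zero real analytic function on $G^2$. There is $\vartheta=\vartheta(N)>0$ such that $\{s_1\le\delta\}$ has Haar measure $O(\delta^\vartheta)$. By independence, $\{s\le\delta\}$ has Haar measure $O(\delta^{\varkappa})$, with $\varkappa=\vartheta(g-2)$.

The product of the last two commutators has density $\sum_\pi(\dim\pi)^{-3}\chi_\pi$, the sum being over irreducible representations. This is bounded by $\sum_\pi(\dim\pi)^{-2}<\infty$. Therefore, for any function $H$ supported in $\{s\le2\delta\}$,
\begin{equation}\label{eq:small}
\|\varrho_H\|_\infty\le C\delta^\varkappa\|H\|_\infty .
\end{equation}
Apply this to non-negative regular functions and use \eqref{eq:nu}. We find that $\{s\le2\delta\}\subset M$ has symplectic volume $O(\delta^\varkappa)$.

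From now on assume that $\varkappa>4m$, which defines $g_0$. Take a dyadic partition of unity $(\chi_\delta)$ on $(0,\infty)$, with $\chi_\delta$ supported in $[\delta/2,2\delta]$, and set $W_\delta=W\chi_\delta(s)$. These observables are regular, and their derivatives of order $j$ are $O(\delta^{-j})$.

\smallskip
\textbf{Step 3: the exact expansion.} On $\{s>0\}$, any invariant vector field $\partial$ on $G^S$ lifts to a vector field $\tilde\partial$ on $R_S$. We construct it by restoring the relation \eqref{eq:rel} with the first $g-2$ handles, using $\Gamma^*(\Gamma\Gamma^*)^{-1}$. The field $s\tilde\partial$ is smooth on $R_S$. Integration by parts gives $\partial\varrho_H=\varrho_{\operatorname{div}(H\tilde\partial)}$.

Iterating this identity and using \eqref{eq:small}, we obtain $\|\varrho_{W_\delta}\|_{C^j}\le C\delta^{\varkappa-2j}$. So $\varrho_W=\sum_\delta\varrho_{W_\delta}$ converges in $C^{2m}(G^S)$, and
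\[
\YM_a(W)=\sum_{k<m}T^k\sum_\delta\sE_k(W_\delta)+O(T^m).
\]

\smallskip
\textbf{Step 4: the Feynman coefficients.} By Lemma \ref{lem:bound} and Steps 1 and 2, the absolute value of the integrand of $\sF_k(W_\delta)$ has integral $O(\delta^{\varkappa-4k})$. On $\{s>0\}$, whose complement is negligible, the integrand of $\sF_k(W)$ is the locally finite sum of these integrands. For $k<m$ the integral $\sF_k(W)$ thus converges absolutely, and equals $\sum_\delta\sF_k(W_\delta)$.

Apply Theorem \ref{thm:formal} to each $W_\delta$ and sum over $\delta$. With $c_m(T)$ the truncation of $c(T)$ at order $m$, this gives
\[
\sum_{k<m}\sF_k(W)T^k=c_m(T)\,\YM_a(W)+O(T^m).
\]
Dividing by the same identity for $W=1$ proves the theorem.
\end{proof}

\section{Appendix}

\subsection{Makeenko--Migdal equations at a crossing}

We check that (MM) gives the equation of \cite{MM,Lev17,DGHK}. For simplicity, take the coprime case. Let a loop have a simple crossing, and let $h_1,h_2$ be the holonomies of the two loops obtained by splitting it there. Write $\tr=\Tr/N$, and let $f_1,\dots,f_4$ be the faces around the crossing in cyclic order, with $f_1$ between the two outgoing strands.

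Put a puncture $y$ near the crossing, with holonomy $U$. Each strand may pass on either side of $y$. In the four resulting positions, $y$ lies in the four corners, and the Wilson loop is
\[
\tr(h_1h_2),\qquad\tr(h_1Uh_2),\qquad\tr(h_1h_2U),\qquad\tr(h_1Uh_2U).
\]
The second and third correspond to $f_1$ and $f_3$. By (S3), the derivative of each term in $a_y$ at $0$ is the derivative of $\sZ(\tr(h_1h_2))$ in the area of the corresponding face. The alternating sum of the four terms is $-\tr(h_1(U-1)h_2(U-1))$, which vanishes to second order at $U=1$. So (MM) gives
\begin{align*}
(\partial_{f_1}-\partial_{f_2}+\partial_{f_3}-\partial_{f_4})\,\sZ(\tr(h_1h_2))
&=-\sum_i\sZ\big(\tr(h_1e_ih_2e_i)\big)\\
&=\sZ\big(\tr h_1\,\tr h_2-N^{-2}\tr(h_1h_2)\big).
\end{align*}
This is the Makeenko--Migdal equation for $\SU(N)$.

\end{document}
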